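\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathsf D}
\newcommand{\B}{\mathsf B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Steady waves with surface tension on deep water:\\ non-symmetric waves, spatial chaos and rigidity}
\author{Claude}
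\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two-dimensional irrotational steady waves with surface tension on water of infinite depth. At every speed slightly below the least speed of linear waves, we construct small-amplitude waves that realize an arbitrary bi-infinite sequence of symbols. This yields non-symmetric periodic waves and spatial chaos. We also prove that gravity is indispensable. Without it, every steady flow whose speed is bounded above and below is uniform or is one of Crapper's explicit waves; no periodicity, symmetry or smallness is assumed. The same profiles are the only ones for constant vorticity without gravity and surface tension.
\end{abstract}

\section{Introduction}

This paper is about the symmetry of two-dimensional steady water waves. Most existence proofs impose symmetry about a vertical line from the start. Kozlov and Lokharu \cite{KL} showed that it can fail for small gravity waves with vorticity on finite depth. They reduced the problem to a finite-dimensional Hamiltonian system and found non-symmetric solutions by a dimension count, which does not give periodic ones. The numerical evidence to which they refer concerns a different situation: irrotational waves with surface tension on deep water. This is the situation treated here.

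Non-symmetric irrotational waves were first computed by Zufiria \cite{Z1,Z2}; for capillary-gravity waves on deep water see \cite{SS,WVM,GWV}. Rigorous results are fewer. On finite depth, centre-manifold reduction gives many multi-pulse capillary-gravity waves \cite{BGT,BG}. M{\ae}hlen and Svensson Seth \cite{MS} found non-symmetric periodic solutions of the capillary-gravity Whitham equation. For deep water, the study of two resonant modes led instead to conditional non-existence results \cite{Se}. Recently Wang, Yan and Zhou \cite{WYZ} constructed non-symmetric periodic waves on finite depth by placing concentrated vortices in the flow. They also recall the history of the question, and report work in progress by Buffoni, Dahne, Ehrnstr\"om and Svensson Seth on high-order resonances. On deep water the usual centre-manifold reduction is unavailable, because the spatial spectrum has no gap. Iooss and Kirrmann \cite{IK} nevertheless obtained two symmetric solitary waves there, each consisting of one wave packet. Such waves decay only like $x^{-2}$, see \cite{Sun,ADG}.

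Our first result, Theorem \ref{T1}, makes use of this slow decay. Two wave packets interact through their overlap, which is exponentially small in their distance, and through the mean flow that they induce, which is algebraically small. The two effects can balance, so that $n$ packets form a bound cluster. At much larger distances only the algebraic interaction is left, and its sign is the same for all clusters. Clusters of different sizes can therefore be lined up in any order. We obtain non-symmetric periodic waves of arbitrarily small amplitude, exponentially many periodic waves of a given speed, and uncountably many aperiodic waves. The periods grow as the amplitude decreases, so there is no conflict with \cite{Se}.

The description of solitary waves as interacting particles goes back to Gorshkov and Ostrovsky \cite{GO}. The mean-flow term is that of Dysthe \cite{Dy}, and our frequency splitting is of the kind used in \cite{Gr}. Coding by several homoclinic orbits is familiar in finite dimensions \cite{TS}. We need no transversality, which here would be an exponentially small effect: the phases that it would fix are kept as variables on a torus.

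Our second result, Theorem \ref{T2}, shows that nothing of this kind happens without gravity. In that case Crapper \cite{Cr} found an explicit family of symmetric periodic waves in 1957. Okamoto \cite{Ok} proved their uniqueness among symmetric periodic waves satisfying a positivity condition. We show that there are no other steady waves at all. It is known that the capillary boundary condition continues into the fluid as a Riccati equation \cite{Cro,WC}. We observe that the corresponding linear system produces two maps into the unit disc with the same critical points. We then compare their hyperbolic metrics, as Heins \cite{He} did for Blaschke products. The theorem also shows that the profiles found by Hur and Wheeler \cite{HW} for constant vorticity are the only ones.

Pure gravity waves are not covered by these results, and we do not decide whether any of our solitary waves is non-symmetric.

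Section 2 contains the formulation and the two theorems. In Section 3 the problem is reduced to a function of finitely many variables, first for one cluster and then for a periodic chain of clusters. Theorem \ref{T1} is proved in Section 4 and Theorem \ref{T2} in Section 5.

\section{Statement of the Problem}

In a frame moving with the wave, let the water occupy the image of the half-plane $\C_-=\{w=t+is: s<0\}$ under a conformal map $z$, smooth up to the boundary. The complex potential is $cw$ with $c>0$, so the speed of the fluid is $c/|z'|$. We assume that
\begin{equation}\label{reg}
0<\inf|z'|\le\sup|z'|<\infty .
\end{equation}
The free surface $z(\R)$ has inclination $\vartheta=\arg z'$ and curvature $\kappa=\vartheta'/|z'|$. With gravity $g\ge0$ and surface tension $T>0$, Bernoulli's equation is
\begin{equation}\label{bern}
\frac{c^2}{2|z'|^2}+g\Im z-T\kappa=\text{const}\qquad\text{on }\R .
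\end{equation}
A wave is \emph{symmetric} if its surface is symmetric about some vertical line.

\subsection{Scaling and variational form}

Let $g>0$, and choose units in which $g=T=1$. We take the constant in \eqref{bern} equal to $c^2/2$, and look for $z$ such that $\Im(z-w)$ is the bounded harmonic extension of the surface elevation $y(t)$. Then $z'\to1$ at great depth, and on the real line
\[
z'=1+\Lambda y+iy',\qquad \Lambda y(t)=\frac1\pi\,{\rm p.v.}\!\int_\R\frac{y(t)-y(r)}{(t-r)^2}\,dr .
\]
The operator $\Lambda$ has symbol $|k|$. If $\sup|z'-1|<1$, then $z$ is univalent and the surface is a graph.

We use a variational form of Babenko's type, compare \cite{Bu}. Put $\D y=(y,y',\Lambda y)$ and
\[
\cJ(y)=\int F(\D y)\,dt,\qquad
F(y,v,u)=\tfrac12y^2(1+u)-\tfrac{c^2}2yu+\sqrt{(1+u)^2+v^2}-1-u .
\]
The integral is over $\R$ or over one period. Let $F_0,F_1,F_2$ be the derivatives of $F$ in $y,v,u$, evaluated at $\D y$. The $L^2$-gradient of $\cJ$ is
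\[
\cG(y)=\D^*(F_0,F_1,F_2)=F_0-F_1'+\Lambda F_2 .
\]

\begin{lemma}\label{equiv}
Let $y$ belong to $H^2(\R)$, or be periodic and locally in $H^2$, and let $\sup|z'-1|<1$. If $\cG(y)=0$, then \eqref{bern} holds.
\end{lemma}

\begin{proof}
We have $F_1=\sin\vartheta$ and
\begin{equation}\label{F2}
F_2=\tfrac12y^2-\tfrac{c^2}2y+\cos\vartheta-1 .
\end{equation}
Hence $f=y-\kappa-c^2/2$ satisfies $f\Re z'=F_0-F_1'-c^2/2$ and $f\Im z'=F_2'$. So $\cG(y)=0$ means that $f\,\overline{z'}=-c^2/2-(\Lambda F_2+iF_2')$. The last bracket extends to a holomorphic function of Hardy class in $\C_-$ which vanishes at infinite depth. The same is then true of $f|z'|^2+c^2/2$. This function is real on the boundary, so it is zero.
\end{proof}

\subsection{Dispersion equation}

We can write
\[
\cG(y)=\cL y+\D^*N(\D y),\qquad \cL=1-c^2\Lambda-\partial_t^2 ,
\]
where $N$ is analytic near $0\in\R^3$ and vanishes there to second order. The dispersion equation $k^2-c^2|k|+1=0$ has real roots exactly when $c^2\ge2$. We take
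\[
c^2=2-\eps^2
\]
with a small $\eps>0$. The symbol of $\cL$ is then $(|k|-1)^2+\eps^2|k|>0$.

\subsection{Main results}

\begin{theorem}\label{T1}
Let $g=T=1$ and $m\ge2$. There is a constant $C$ such that, for every sufficiently small $\eps>0$, there are $R>1$ and $L_0$ with the following property. For every $L\ge L_0$ and every sequence $(n_i)\in\{1,\dots,m\}^{\Z}$ there is a smooth steady wave with $c^2=2-\eps^2$, whose surface is a graph and whose elevation satisfies
\begin{equation}\label{shape}
\Big|y(t)-\frac{4\eps}{\sqrt{11}}\sum_{i}\sum_{j=1}^{n_i}\sech\big(\eps(t-t_{ij})\big)\cos(t+\phi_{ij})\Big|\le C\eps^2,\qquad t\in\R .
\end{equation}
Here $\phi_{ij}\in\R$ and
\[
\log\tfrac1\eps\le\eps(t_{i,j+1}-t_{ij})\le\tfrac54\log\tfrac1\eps,\qquad L\le t_{i+1,1}-t_{i1}\le RL .
\]
Moreover:

(i) if the sequence has period $M\ge2$, then the wave is periodic, with a period in $[ML,RML]$;

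(ii) the wave determines the sequence up to a shift, and it is non-symmetric unless the reversed sequence is a shift of $(n_i)$;

(iii) for each $n\le m$ there is also a solitary wave $y\in H^2(\R)$ of the same speed, which satisfies \eqref{shape} with a single cluster of $n$ packets.
\end{theorem}

For example, repeating the word $123$ or the word $112122$ gives a non-symmetric periodic wave. At the given speed there are at least $m^M/M$ geometrically distinct waves of period at most $RML$.

In the next theorem $z$ need not be injective. For $g=0$, equation \eqref{bern} is of the form \eqref{curv}.

\begin{theorem}\label{T2}
Let $z$ be holomorphic in $\C_-$, of class $C^2$ up to the boundary, and satisfy \eqref{reg}. Suppose that
\begin{equation}\label{curv}
\kappa=\alpha|z'|^{-2}+\beta\qquad\text{on }\R
\end{equation}
for some $\alpha,\beta\in\R$. Then
\begin{equation}\label{crapper}
z'(w)=C\left(\frac{1-\rho\,e^{-ik(w-t_0)}}{1+\rho\,e^{-ik(w-t_0)}}\right)^2
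\end{equation}
with $C\in\C\setminus\{0\}$, $0\le\rho<1$, $k>0$ and $t_0\in\R$. In particular, every steady pure capillary wave on deep water is flat or, up to a rigid motion, a wave of Crapper.
\end{theorem}

\section{Reduction to a finite dimensional system}

\subsection{Spectral decomposition}

Let $\Pi$ be the projection onto the frequencies $||k|-1|\le1/6$. Let $\cX_\eps$ be the space of $A\in H^1(\R;\C)$ with spectrum in $[-1/(6\eps),1/(6\eps)]$, regarded as a real Hilbert space. The real functions in the range of $\Pi$ are exactly
\[
EA=a+\bar a,\qquad a(t)=\eps A(\eps t)e^{it},\qquad A\in\cX_\eps .
\]

\begin{lemma}\label{dysthe}
Let $A$ range over a ball of fixed radius in $\cX_\eps$, and let $\eps$ be small. The equation $(1-\Pi)\cG(y)=0$ has a solution $y=Y(A)\in H^2(\R)$ with $\Pi Y(A)=EA$, analytic in $A$, such that
\[
\|Y(A)\|_{H^2}=O(\eps^{1/2}),\qquad \|\D(Y(A)-EA)\|_{L^\infty}+\eps^{1/2}\|Y(A)-EA\|_{H^2}=O(\eps^2).
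\]
The functional $\cE(A)=\eps^{-3}\cJ(Y(A))$ satisfies $\cE=\cE_0+\eps\cE_1+O(\eps^2)$ in $C^3$, where
\begin{align*}
\cE_0(A)&=\int|A'|^2+|A|^2-\tfrac{11}4|A|^4,\\
\cE_1(A)&=\int(1+c_1|A|^2)\Im(\bar AA')-4|A|^2\Lambda|A|^2 ,
\end{align*}
and $c_1$ is a real constant.
\end{lemma}

\begin{proof}
Put $|f|_j=\|(1+|k|)^j\hat f\|_{L^1}+\eps^{1/2}\|f\|_{H^j}$. The norm $|\cdot|_1$ is an algebra norm with a constant independent of $\eps$. So on a fixed ball of the norm $|\cdot|_2$, the map $\cG$, measured in $|\cdot|_0$, and the functional $\eps\cJ$ are analytic with bounds independent of $\eps$. The operator $\cL$ is uniformly invertible on the range of $1-\Pi$, and $|EA|_2\le C\eps\|A\|_{H^1}$. The implicit function theorem gives $Y$, with $|Y(A)-EA|_2=O(\eps^2)$.

Expand $\cJ(Y(A))$ in powers of $y_1=EA$. The terms of degree at least six contribute $O(\eps^{-4}\eps^6)$ to $\cE$ and, by Cauchy's estimates, to its derivatives. The terms of degree three and five vanish, since three or five frequencies of $y_1$ cannot add up to zero. At $k=1+\eps\xi$ the symbol of $\cL$ is $\eps^2(\xi^2+1+\eps\xi)$, which gives the quadratic parts of $\cE_0$ and $\cE_1$. With $u=\Lambda y_1$ and $v=y_1'$, the quartic term is
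\begin{equation}\label{quartic}
\int\big(\tfrac12u^2v^2-\tfrac18v^4\big)-\tfrac12\int G\,\cL^{-1}G,\qquad G=uy_1+(uv)'+\tfrac12\Lambda(y_1^2-v^2).
\end{equation}
The spectrum of $G$ lies within $1/3$ of the points $0,\pm2$. To leading order $G=2|a|^2+a^2+\bar a^2$, and the first integral in \eqref{quartic} is $\frac14\int|a|^4$.

All symbols in \eqref{quartic} are smooth, except those acting on the part of $G$ near frequency zero. Frequencies $k_1$ of $a$ and $-k_2$ of $\bar a$ enter that part with the factor
\[
k_1+k_2+|k_1-k_2|(1-k_1k_2),
\]
whose last term is of second order at $k_1=k_2=1$. The symbol of $\cL^{-1}$ is $1+2|k|+O(k^2+\eps^2)$ near zero, and $1+O(\eps^2)$ at $k=\pm2$. So, if the symbol of \eqref{quartic} is expanded to first order in the deviations of the frequencies from $\pm1$, the result is
\[
\int\big(\tfrac14-2-1\big)|a|^4-4|a|^2\Lambda|a|^2
\]
plus a real local term containing one derivative of $A$. The latter can only be a multiple of $\eps^4\int|A|^2\Im(\bar AA')$.

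The remainder of the symbol is $O(\eps^2(1+\max\xi_j^2))$, where $\xi_j$ are the frequencies of the four factors $A,A,\bar A,\bar A$. They add up to zero, so the two largest are comparable in modulus. Estimating two Fourier transforms in weighted $L^2$ and two in $L^1$, we see that the remainder contributes to $\cE$ a quartic form of norm $O(\eps^2)$ on $H^1$.
\end{proof}

\subsection{Clusters of wave packets}

We say that a function on a product of circles and compact intervals satisfies the \emph{face condition} if, for each interval variable, the corresponding partial derivative is positive on one of the two faces where this variable is extreme, and negative on the other.

Let $\cP_n$ be the $(2n-1)$-dimensional set of parameters
\[
p=(\phi_1,\psi_1,\dots,\psi_{n-1},\ell_1,\dots,\ell_{n-1}),\quad \phi_1\in\R/2\pi\Z,\quad|\psi_j|\le1,\quad \log\tfrac1\eps\le\ell_j\le\tfrac54\log\tfrac1\eps .
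\]
They define positions and phases by $X_1=0$, $X_{j+1}=X_j+\ell_j$ and $\phi_{j+1}=\phi_j+\psi_j$.

We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\R)$. For a weight $\varrho$ we put
\[
\|f\|_{j,\varrho}=\sup_t\ \varrho(t)^{-1}\|f\|_{H^j(t-1,t+1)} .
\]
Our weights are $\varrho_0=(1+t^2)^{-1}$ and sums of its translates, so that $\varrho_0*\varrho\le C\varrho$. The convolution kernels of $\Lambda$ and $\cL^{-1}$ are smooth away from the origin, and they are $O(t^{-2})$ at infinity together with their derivatives. Hence $\Lambda$ and $\cL^{-1}$ are bounded operators of orders $1$ and $-2$ in these norms. For fixed $\eps$ the bounds do not depend on the choice of translates.

\begin{proposition}\label{cluster}
Let $n\le m$ and let $\eps$ be small. There are $y_p\in H^2(\R)$, numbers $\lambda_\nu(p)$ and functions $Z_p^\nu\in C_c^\infty(\R)$ supported in a fixed interval, $\nu=1,\dots,2n$, all smooth in $p\in\cP_n$, with the following properties.

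(a) $\cG(y_p)=\sum_\nu\lambda_\nu(p)Z_p^\nu$, $\|y_p\|_{H^2}=O(\eps^{1/2})$, and uniformly in $t$
\[
y_p(t)=\frac{4\eps}{\sqrt{11}}\sum_{j=1}^n\sech(\eps t-X_j)\cos(t+\phi_j)+O(\eps^2).
\]

(b) The map $(h,\mu)\mapsto\big(\cG'(y_p)h-\sum\mu_\nu Z_p^\nu,\ (\langle h,Z_p^\nu\rangle)_\nu\big)$ is an isomorphism of $H^2\times\R^{2n}$ onto $L^2\times\R^{2n}$.

(c) The scalar products of the $Z_p^\nu$ with $y_p'$ and with the $2n-1$ derivatives $\partial_py_p$ form an invertible matrix.

(d) The function $V(p)=\cJ(y_p)$ satisfies the face condition.

(e) The norms $\|y_p\|_{2,\varrho_0}$ are bounded on $\cP_n$. The functions $q_1(p)=-\int y_p$ and $q_2(p)=\int F_2(\D y_p)$ are continuous and positive.
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} The function $Q=\frac2{\sqrt{11}}\sech$ is a critical point of $\cE_0$. The kernel of the Hessian at $Q$ is spanned by $Q'$ and $iQ$, see \cite{We}. Let $A_p$ be the projection of $\sum_je^{i\phi_j}Q(\cdot-X_j)$ to $\cX_\eps$. The projection changes this sum and its derivatives by exponentially small amounts. Let $X_1$ be free for the moment, and let $\mathcal T_p$ be the span of the $2n$ derivatives $\partial_\nu A_p$ in the variables $X_j,\phi_j$. Let $\mathcal T_p^\perp$ be its $L^2$-orthogonal complement in $\cX_\eps$.

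The Hessian $d^2\cE_0(A_p)$ is invertible on $\mathcal T_p^\perp$, uniformly for small $\eps$. Otherwise there would be unit vectors $B\in\mathcal T_p^\perp$ whose images tend to zero as $\eps\to0$. Each weak limit of $e^{-i\phi_j}B(\cdot+X_j)$ lies in the above kernel and is orthogonal to it, so it vanishes. The potential terms in $d^2\cE_0(A_p)(B,B)$ then tend to zero, and this expression tends to $2$, a contradiction.

Since $e^{-\ell_j}\le\eps$, the differential $d\cE(A_p)$ and its derivatives in the parameters are $O(\eps)$. The contraction principle gives $B_p\in\mathcal T_p^\perp$ such that $d\cE(A_p+B_p)$ vanishes on $\mathcal T_p^\perp$, and $B_p$ and its first derivatives are $O(\eps)$. Put $y_p=Y(A_p+B_p)$ and, provisionally, $Z_p^\nu=E\partial_\nu A_p$. Then (a) holds. The operator $(1-\Pi)\cG'(y_p)$ is invertible on the range of $1-\Pi$, and eliminating this block reduces (b) to the invertibility just proved.

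The matrix $\langle\partial_{\nu'}y_p,Z_p^\nu\rangle$ equals $2\eps$ times the Gram matrix of the $\partial_\nu A_p$, up to $O(\eps^2)$, so it is invertible. Replacing every $(X_j,\phi_j)$ by $(X_j+\eps\delta,\phi_j-\delta)$ translates $y_p$ by $\delta$. This gives (c).

\emph{Step 2: the faces.} By the estimates of Step 1, $\eps^{-3}V=\cE(A_p)+O(\eps^2)$ in $C^1$. In $\cE_0(A_p)$, the equation $-Q''+Q=\frac{11}2Q^3$ shows that two neighbouring packets contribute
\[
(11-22)\cos\psi_j\int Q^3\,Q(\cdot-\ell_j)=-c_2e^{-\ell_j}\cos\psi_j+O(\eps^2),\qquad c_2>0 .
\]
All other cross terms are $O(\eps^2\log\frac1\eps)$. In $\cE_1(A_p)$, the terms containing a pointwise product of two different packets are $O(\eps\log\frac1\eps)$. The same bounds hold for the derivatives in $p$. Hence, in $C^1(\cP_n)$,
\begin{equation}\label{V}
\eps^{-3}V=\text{const}-c_2\sum_je^{-\ell_j}\cos\psi_j+\eps\sum_{j<l}U(X_l-X_j)+O(\eps^{3/2}),
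\end{equation}
where $U(d)=-8\langle Q^2,\Lambda Q^2(\cdot-d)\rangle$. From the kernel of $\Lambda$ we get
\[
U'(d)=-\frac{16}\pi\Big(\int Q^2\Big)^2d^{-3}\,(1+o(1)),\qquad d\to\infty .
\]
On the faces $\psi_j=\pm1$ the derivative of \eqref{V} in $\psi_j$ has the sign $\pm$, because $e^{-\ell_j}\ge\eps^{5/4}$. The derivative in $\ell_j$ is $c_2e^{-\ell_j}\cos\psi_j$ minus a positive quantity comparable to $\eps(\log\frac1\eps)^{-3}$. It is positive when $e^{-\ell_j}=\eps$ and negative when $e^{-\ell_j}=\eps^{5/4}$. This proves (d).

\emph{Step 3: compact supports.} From now on $\eps$ is fixed. The spectrum of $Z_p^\nu$ is compact and avoids zero. Replace $Z_p^\nu$ by $(\chi\,\partial_t^{-1}Z_p^\nu)'$, where $\chi$ is a smooth cut-off equal to $1$ on a long interval. This change is arbitrarily small in $C^1(\cP_n;L^2)$. By (b) and the implicit function theorem, the equation in (a) can be restored by changes of $y_p$ and $\lambda_\nu$ which are arbitrarily small in $C^1$. Properties (a)--(d) persist. The new $Z_p^\nu$ have compact support and zero integral.

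\emph{Step 4: decay and signs.} Write $N(\D y_p)=(\B_0+\B_1)\D y_p$ with matrices $\B_0,\B_1\in H^1$, where $\B_0$ has compact support and $\B_1$ is as small as we like. This can be done uniformly in $p$. Then
\[
(\cL+\D^*\B_1\D)y_p=\sum_\nu\lambda_\nu Z_p^\nu-\D^*\B_0\D y_p .
\]
The right side is bounded in $\|\cdot\|_{0,\varrho_0}$. The operator on the left is inverted by the same Neumann series in the Sobolev norms and in the weighted norms. So $\|y_p\|_{2,\varrho_0}$ is bounded.

Integrating the equation in (a) over $\R$ now gives $q_1=\int y_p\Lambda y_p>0$. By \eqref{F2} and Lemma \ref{dysthe},
\[
q_2=\tfrac{c^2}2q_1+\int\big(\tfrac12y_p^2+\cos\vartheta-1\big)=\tfrac12\int\big(c^2y_p\Lambda y_p+y_p^2-y_p'^2\big)+o(\eps)=2n\eps\int Q^2+o(\eps)>0 .
\]
These formulas also show the continuity of $q_1$ and $q_2$.
\end{proof}

\subsection{Periodic chains of clusters}

Fix a small $\eps$. By Proposition \ref{cluster}(e) there are $e_\pm>0$ such that
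\begin{equation}\label{e}
e_-\le e(p,\tilde p):=\tfrac2\pi\big(q_1(p)q_2(\tilde p)+q_2(p)q_1(\tilde p)\big)\le e_+
\end{equation}
for all $p,\tilde p\in\cP_1\cup\dots\cup\cP_m$. Put $R=1+4e_+/e_-$.

Let $(n_i)$ have period $M\ge2$. Our parameters are $M$-periodic sequences $p_i\in\cP_{n_i}$ and $L_i\in[L,RL]$. Choose points $x_i$ with $x_{i+1}-x_i=L_i$, and put
\[
P=\sum_{i=1}^ML_i,\quad y_i=y_{p_i}(\cdot-x_i),\quad Z_i^\nu=Z_{p_i}^\nu(\cdot-x_i),\quad y^0=\sum_{i\in\Z}y_i,\quad\varrho=\sum_{i\in\Z}\varrho_0(\cdot-x_i).
\]
We look for a $P$-periodic function $y$ and multipliers $\lambda_{i\nu}$, $M$-periodic in $i$, such that
\begin{equation}\label{chain}
\cG(y)=\sum_{i,\nu}\lambda_{i\nu}Z_i^\nu,\qquad\langle y-y_i,Z_i^\nu\rangle=0\quad\text{for all }i,\nu .
\end{equation}
In the rest of this section, constants and lower bounds for $L$ may depend on $\eps$ and $m$. They do not depend on $M$, on the sequence $(n_i)$ or on the parameters.

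\begin{lemma}\label{glue}
For large $L$, problem \eqref{chain} has a solution, smooth in the parameters, with
\[
\|y-y^0\|_{2,\varrho}+\sup_{i,\nu}|\lambda_{i\nu}-\lambda_\nu(p_i)|\le CL^{-2}.
\]
\end{lemma}

\begin{proof}
We first show that, for periodic $h$ and $\mu$,
\begin{equation}\label{apriori}
\|h\|_{2,\varrho}+\sup|\mu_{i\nu}|\le C\Big(\big\|\cG'(y^0)h-\textstyle\sum\mu_{i\nu}Z_i^\nu\big\|_{0,\varrho}+\sup|\langle h,Z_i^\nu\rangle|\Big).
\end{equation}
Suppose that along a sequence of chains with $L\to\infty$ the left side equals $1$ and the bracket tends to zero. In each chain choose any cluster and move it to the origin. Along a subsequence, its parameter tends to some $p$, its multipliers converge, and $h$ converges weakly in $H^2_{\rm loc}$. The limit has finite norm $\|\cdot\|_{2,\varrho_0}$ and, with the limiting multipliers, lies in the kernel of the map in Proposition \ref{cluster}(b). So it is zero. Since the cluster was arbitrary, $\sup|\mu_{i\nu}|\to0$, and $h(\cdot+x_i)\to0$ in $H^1_{\rm loc}$ uniformly in $i$.

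We have $\cG'(y^0)=\cL+\D^*\B\D$ with $\B=N'(\D y^0)$. On unit intervals the $H^1$-norm of $\B$ is at most $C\varrho$, and it is also $O(\eps^{1/2})$. By the latter bound,
\[
\|f\|_{H^2}\le C\big(\|\cG'(y^0)f\|_{L^2}+\|f\|_{L^2}\big),\qquad f\in H^2(\R).
\]
Apply this to $f=\chi(\cdot-x_i)h$ with $\chi\in C_c^\infty$. The commutators of $\D$ and $\D^*$ with the cut-off have order zero and kernels decaying like the inverse square of the distance, so their contribution tends to zero. Hence $h(\cdot+x_i)\to0$ in $H^2_{\rm loc}$, and $\D h(\cdot+x_i)\to0$ in $H^1_{\rm loc}$, uniformly in $i$. Far from the points $x_i$ the matrix $\B$ is small. It follows that $\|\B\D h\|_{1,\varrho}\to0$. Then $\|\cL h\|_{0,\varrho}\to0$ and so $\|h\|_{2,\varrho}\to0$. This contradiction proves \eqref{apriori}. On periodic functions the linear problem is Fredholm of index zero, so it is uniquely solvable.

At any point, all clusters other than the nearest one add up to $O(L^{-2})$. Therefore
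\[
\big\|N(\D y^0)-\textstyle\sum_iN(\D y_i)\big\|_{1,\varrho}+\sup|\langle y^0-y_i,Z_i^\nu\rangle|\le CL^{-2}.
\]
Thus $y^0$ and $\lambda_\nu(p_i)$ solve \eqref{chain} up to $O(L^{-2})$, and the contraction principle gives a locally unique solution with the stated bound. The parameters enter \eqref{chain} only through $P$, the smooth functions $Z_i^\nu$ and the numbers $\langle y_i,Z_i^\nu\rangle$. After rescaling to a fixed period, smooth dependence follows from the implicit function theorem.
\end{proof}

\subsection{The reduced action}

Let $W$ be the value of $\cJ$, over one period, at the solution of Lemma \ref{glue}. It is a smooth function of $p_1,\dots,p_M$ and $L_1,\dots,L_M$.

\begin{lemma}\label{reduced}
For large $L$,
\begin{align}
\partial_{p_j}W&=\partial_pV(p_j)+O(L^{-2}),\label{dp}\\
\partial_{L_j}W&=-\sum_{i\le j<l}\frac{e(p_i,p_l)}{(x_l-x_i)^3}+O(L^{-7/2}),\label{dL}
\end{align}
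where $i$ and $l$ run over $\Z$. If all $\partial_{p_j}W$ vanish and all $\partial_{L_j}W$ are equal, then $\cG(y)=0$.
\end{lemma}

\begin{proof}
Let $\partial$ be a derivative in $p_j$, or the derivative in $x_j$ with the period and the other points modulo $P$ fixed. Differentiating the constraints in \eqref{chain}, we get
\begin{equation}\label{mult}
\partial W=\sum_\nu\lambda_{j\nu}\big(\langle\partial y_j,Z_j^\nu\rangle-\langle y-y_j,\partial Z_j^\nu\rangle\big)=\sum_\nu\lambda_{j\nu}\big(\langle\partial y_j,Z_j^\nu\rangle+O(L^{-2})\big).
\end{equation}
This proves \eqref{dp}. Since $\partial_{x_j}=\partial_{L_{j-1}}-\partial_{L_j}$, the last assertion follows from \eqref{mult} and Proposition \ref{cluster}(c).

To prove \eqref{dL} we stretch the $j$-th gap. Let $\xi(t)=\xi_0((t-x_j)/L)$, where $\xi_0$ is smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Let $\Phi_\delta$ be the diffeomorphism of $\R$ which fixes $x_j$ and has derivative $1+\delta\sum_{k\in\Z}\xi'(\cdot-kP)$. It is a translation near the support of each $Z_i^\nu$. So $y\circ\Phi_\delta^{-1}$ satisfies exactly the constraints of the chain in which $L_j$ is replaced by $L_j+\delta$. It differs from the solution for that chain by $O(\delta)$ in $H^1$, and that solution is a constrained critical point of $\cJ$. Their actions therefore differ by $O(\delta^2)$, and
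\[
\partial_{L_j}W=\frac d{d\delta}\Big|_{\delta=0}\cJ(y\circ\Phi_\delta^{-1}).
\]

Under a single stretching $t\mapsto t+\delta\xi(t)$, the first variations of $dt$, $y'$ and $\Lambda y$ at corresponding points are $\xi'dt$, $-\xi'y'$ and $-\xi'\Lambda y+\int K(t,r)y(r)\,dr$, where
\[
K(t,r)=\frac1\pi\left[\frac{2(\xi(t)-\xi(r))}{(t-r)^3}-\frac{\xi'(t)+\xi'(r)}{(t-r)^2}\right]
=\frac1\pi\,\partial_r\,\frac{\xi(t)-\xi(r)-\xi'(t)(t-r)}{(t-r)^2}.
\]
This follows from the integral formula for $\Lambda$, since $\int K(t,r)\,dr=0$. Summing over the translates of $\xi'$ turns the integral over one period into an integral over $\R$:
\begin{equation}\label{stress}
\partial_{L_j}W=\int_\R\xi'\,(F-y'F_1-F_2\Lambda y)\,dt+\iint_{\R^2}K(t,r)F_2(t)y(r)\,dt\,dr .
\end{equation}
The bracket in the first integral is $O(|\D y|^2)$, and $\D y=O(L^{-2})$ on the support of $\xi'$. So this integral is $O(L^{-4})$.

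For the second integral, write $K(t,r)=L^{-3}K_0((t-x_j)/L,(r-x_j)/L)$. The kernel $K_0$ is smooth. The suprema of $|K_0|+|\nabla K_0|$ over the unit squares of the plane have a finite sum, because the decay is quadratic along two strips and cubic elsewhere. By Lemma \ref{glue},
\[
y=\sum_iy_i+O(L^{-2}\varrho),\qquad F_2=\sum_iF_2(\D y_i)+O(L^{-2}\varrho).
\]
Cut off the $i$-th terms outside $|t-x_i|\le L^{1/2}$. On any interval of length $L$, the discarded parts and the error terms have $L^1$-norm $O(L^{-1/2})$. On the parts that are kept, the arguments of $K_0$ vary by $O(L^{-1/2})$. Hence the double integral equals
\[
-\sum_{i,l}K(x_i,x_l)\,q_2(p_i)\,q_1(p_l)+O(L^{-7/2}).
\]
Finally, $K(x_i,x_l)=\frac2\pi|x_l-x_i|^{-3}$ if the $j$-th gap separates $x_i$ from $x_l$, and $K(x_i,x_l)=0$ otherwise. This gives \eqref{dL}.
\end{proof}

\section{Non-symmetric steady waves}

The critical points that we need are saddles, and we know nothing about the dependence of $V$ on the overall phase $\phi_1$ of a cluster. The following form of Wa\.zewski's principle requires no such information.

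\begin{lemma}\label{waz}
A smooth function $f$ on a finite product of circles and compact intervals which satisfies the face condition has an interior critical point.
\end{lemma}

\begin{proof}
For each interval variable, the flow of $-\nabla f$ either enters through both faces or leaves through both. Let $\Gamma$ be the union of the exit faces. If there is no critical point, then every orbit reaches $\Gamma$ in finite time, so $\Gamma$ is not empty. By transversality this time depends continuously on the initial point. Thus the product retracts onto $\Gamma$. Freezing the other variables and projecting, we get a retraction of the cube of exit variables onto its boundary, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Solitary waves.} By Proposition \ref{cluster}(d) and Lemma \ref{waz}, $V$ has a critical point $p\in\cP_n$. There $\cG(y_p)$ is orthogonal to the derivatives $\partial_py_p$. It is also orthogonal to $y_p'$, by translation invariance. Parts (a) and (c) of the proposition give $\cG(y_p)=0$, which proves (iii).

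\emph{Periodic sequences.} Consider
\[
f=W+\tfrac12e_-L^{-3}(L_1+\dots+L_M)\qquad\text{on }\ \prod_{i=1}^M\big(\cP_{n_i}\times[L,RL]\big).
\]
For large $L$ it satisfies the face condition in the variables $p_i$, by \eqref{dp}. If $L_j=L$, the sum in \eqref{dL} is at least $e_-L^{-3}$, so $\partial_{L_j}f<0$. If $L_j=RL$, the sum is at most
\[
\frac{e_+}{L^3}\sum_{k\ge0}\frac{k+1}{(R+k)^3}\le\frac{e_+}{(R-1)L^3}=\frac{e_-}{4L^3},
\]
so $\partial_{L_j}f>0$. Hence $f$ has a critical point, and there $\cG(y)=0$ by Lemma \ref{reduced}. By Lemma \ref{equiv} we obtain a steady wave. Its period in the physical plane is also $P$, since $\Lambda y$ has mean zero. Estimate \eqref{shape}, with $t_{i1}=x_i$, follows from Proposition \ref{cluster}(a),(e) and Lemma \ref{glue} when $L$ is large. The required size of $L$ does not depend on the sequence or on $M$.

\emph{Arbitrary sequences.} Repeat the word $n_{-k}\dots n_k$ periodically, and normalize the resulting wave by $x_0=0$. The elevations are bounded in $H^2$ on unit intervals, uniformly in $k$. Along a subsequence all positions and phases converge, and $y$ and $z'$ converge locally uniformly. We can pass to the limit in \eqref{shape} and in Bernoulli's equation, written as
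\[
\vartheta'=|z'|\Big(\frac{c^2}{2|z'|^2}+y-\frac{c^2}2\Big).
\]
This is a Neumann condition for the harmonic function $\log|z'|$, with H\"older continuous data. Repeated use of Schauder's estimates shows that all the waves constructed are smooth.

\emph{Symmetry.} By \eqref{shape}, the set $\{|y|\ge\eps/2\}$ lies within $3/\eps$ of the points $t_{ij}$ and comes within $\pi$ of each of them. For small $\eps$ and large $L$ this set determines the packets and their grouping into clusters, hence the sequence up to a shift. The conformal map with $z'\to1$ is determined by the fluid domain up to a real translation of $w$. So if the surface is symmetric, then $y$ is even about some point, and the reversed sequence is a shift of $(n_i)$. This proves (ii).
\end{proof}

\section{Waves without gravity}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\zeta=z'=e^{\tau+i\vartheta}$. The harmonic function $\tau$ is bounded, and \eqref{curv} reads
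\begin{equation}\label{tau}
-\tau_s=\vartheta'=\alpha e^{-\tau}+\beta e^\tau\qquad\text{on }\R .
\end{equation}
Local estimates for the Neumann problem bound all derivatives of $\tau$ near $\R$, uniformly in $t$. Together with the interior gradient estimate this gives
\begin{equation}\label{grad}
|\zeta'/\zeta|\le\frac C{1+r}\qquad\text{at }w=t-ir,\quad r\ge0 .
\end{equation}

\emph{Step 1: the signs.} Integrating \eqref{grad} along three sides of a square, we get $\vartheta(t)=O(\log|t|)$ for large real $t$. If $\alpha\beta\ge0$, this is compatible with \eqref{tau} only for $\alpha=\beta=0$. Then $\tau$ is constant, by reflection and Liouville's theorem.

If $\alpha\beta<0$, we multiply $z$ by a positive constant to obtain
\begin{equation}\label{sinh}
\vartheta'=\gamma(e^{-\tau}-e^\tau),\qquad\gamma\ne0 .
\end{equation}
Let $\gamma<0$. A limit of translates of $\tau$ attains the value $\sup\tau$ at a boundary point. There $2\gamma\sinh\tau=\tau_s\ge0$, so $\sup\tau\le0$. In the same way $\inf\tau\ge0$. In all these cases \eqref{crapper} holds with $\rho=0$. It remains to treat $\gamma>0$.

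\emph{Step 2: two maps into the disc.} On $\R$ put $B_j=e^{-i\varphi_j}$, where
\[
\varphi_1'=\gamma(1+e^\tau),\qquad\varphi_2'=\gamma(1+e^{-\tau}).
\]
By \eqref{sinh}, the constants of integration can be chosen so that $B_1/B_2=e^{i\vartheta}$. Then
\begin{equation}\label{lin}
B_1'=-i\gamma(B_1+\zeta B_2),\qquad B_2'=-i\gamma(B_2+B_1/\zeta).
\end{equation}
This linear system has holomorphic coefficients in $\C_-$. So $B_1$ and $B_2$ extend holomorphically to $\C_-$ and satisfy it there. In particular,
\begin{equation}\label{crit}
B_1'=\zeta B_2' .
\end{equation}
On a vertical line $w=t-ir$, the vector $b=(B_1,\zeta B_2)$ satisfies
\[
\partial_rb=-\gamma\begin{pmatrix}1&1\\1&1\end{pmatrix}b-i\frac{\zeta'}\zeta\begin{pmatrix}0&0\\0&1\end{pmatrix}b .
\]
The first matrix is positive semidefinite, so \eqref{grad} gives $|b|\le C(1+r)^C$. Since $|B_j|=1$ on $\R$ and $B_j$ is not constant, the Phragm\'en--Lindel\"of principle shows that $|B_j|<1$ in $\C_-$.

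\emph{Step 3: the hyperbolic metrics.} Put $\sigma_j=|B_j'|/(1-|B_j|^2)$ and
\[
h=\tau+\log(1-|B_2|^2)-\log(1-|B_1|^2).
\]
By \eqref{crit} we have $\sigma_1=e^h\sigma_2$. Since $\Delta\log(1-|B_j|^2)=-4\sigma_j^2$, it follows that
\[
\Delta h=4\sigma_2^2\,(e^{2h}-1),
\]
and so $|h|$ is subharmonic. Near the boundary,
\[
1-|B_j(t-ir)|^2=2r\varphi_j'(t)+O(r^2)
\]
uniformly in $t$. Here $\varphi_j'\ge\gamma$ and $\varphi_2'/\varphi_1'=e^{-\tau}$, so $h\to0$ uniformly as $r\to0$. The same expansion bounds $1-|B_j|$ from below on a line $r=r_0$. The Schwarz--Pick lemma on vertical lines then gives $1-|B_j|\ge1/(Cr)$ for $r\ge r_0$. Hence $|h|\le C\log(2+r)$, and the Phragm\'en--Lindel\"of principle yields $h\equiv0$.

\emph{Step 4: integration.} We have shown that $\sigma_1=\sigma_2$. Near a point where $B_2'\ne0$, the map $B_1\circ B_2^{-1}$ is thus a holomorphic local isometry of the hyperbolic disc, and so it is the restriction of an automorphism. Multiplying $B_1$ and $B_2$ by a common constant of modulus one, we get in all of $\C_-$
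\[
B_1=e^{i\theta_0}\frac{B_2-a}{1-aB_2},\qquad0\le a<1,\quad\theta_0\in\R .
\]
Put $f=(1-aB_2)/\sqrt{1-a^2}$. Then \eqref{crit} gives $\zeta=e^{i\theta_0}f^{-2}$, and the second equation in \eqref{lin} gives
\[
f'=\frac{ik}2(1-f^2),\qquad k=\frac{2\gamma}{\sqrt{1-a^2}} .
\]
Therefore $(f-1)/(f+1)=\rho\,e^{-ik(w-t_0)}$ with $\rho\ge0$ and $t_0\in\R$. Since $\Re f>0$ on $\R$, we have $\rho<1$. This is \eqref{crapper}.
\end{proof}

We end with flows of constant vorticity $\omega$, without gravity or surface tension. They may have critical layers and interior stagnation points.

\begin{corollary}
Let the fluid domain be $z(\C_-)$, where $z$ is conformal, smooth up to the boundary, and satisfies \eqref{reg}. Let the stream function $\Psi$ be smooth up to the surface, have bounded second derivatives, and satisfy
\[
\Delta\Psi+\omega=0\ \text{ in the fluid},\qquad\Psi=0\ \text{ and }\ |\nabla\Psi|=q_0\ \text{ on the surface},
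\]
with constants $\omega$ and $q_0>0$. Then $z'$ is given by \eqref{crapper}. So the surface is flat or is a Crapper profile, as in the solutions of \cite{HW}.
\end{corollary}

\begin{proof}
The function $H=(\partial_z^2\Psi)\,z'^2$ is holomorphic and bounded in $\C_-$. On the surface let $\mathbf e=e^{i\vartheta}$ and $\mathbf n=i\mathbf e$. Differentiating $\nabla\Psi=\pm q_0\mathbf n$ along the surface gives $\Psi_{\mathbf{en}}=0$ and $\Psi_{\mathbf{ee}}=\mp q_0\kappa$. Hence
\[
4H/|z'|^2=\Psi_{\mathbf{ee}}-\Psi_{\mathbf{nn}}-2i\Psi_{\mathbf{en}}=\omega\mp2q_0\kappa\qquad\text{on }\R .
\]
So $H$ is real on $\R$, and therefore constant. The last identity is then of the form \eqref{curv}, and Theorem \ref{T2} applies.
\end{proof}

\end{document}
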